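\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\lec}{\lesssim}
\newcommand{\gec}{\gtrsim}
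\newcommand{\wei}[1]{\langle #1\rangle}

\begin{document}
\title{Relaxation rates of small solutions of nonlinear Schr\"odinger equations with many bound states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cubic Schr\"odinger equation in $\R^3$ with a potential having any number of simple eigenvalues, under a finite no-resonance condition and the Fermi golden rule. Every solution whose data are small in $H^1$ and belong to $L^1$ converges locally to a nonlinear bound state or to zero. We show that the distance to the limit is either $O(t^{-3/2})$ or of exact order $t^{-1/(2d-2)}$, where $d$ belongs to an explicit finite list of integers. Every rate in the list occurs. If all lower modes of the $m$-th excited state are linearly unstable, the data converging to that family form a Lipschitz manifold of codimension $2m$.
\end{abstract}

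\tableofcontents

\section{Introduction}

Let $H_0=-\Delta+V$ with a real decaying potential $V$ on $\R^3$, let $\kappa=\pm1$, and consider
\begin{equation}\label{Sch}
i\partial_t\psi=H_0\psi+\kappa|\psi|^2\psi,\qquad \psi(0)=\psi_0\in H^1 .
\end{equation}
The $L^2$-norm and the energy $\cE[\psi]=\frac12(\psi,H_0\psi)+\frac\kappa4\|\psi\|_4^4$ are conserved, where $(f,g)=\int\bar fg$. Hence small data give global solutions which stay small in $H^1$.

Let $e_0<\dots<e_K<0$ be the eigenvalues of $H_0$, with real normalized eigenfunctions $\phi_m$, $m\in I=\{0,\dots,K\}$. From each of them bifurcates a unique branch of real \emph{nonlinear bound states},
\[
H_0Q+\kappa Q^3=EQ,\qquad Q=Q_{m,n}=n\phi_m+O(n^3),\quad (\phi_m,Q)=n,\quad 0\le n\ll1 .
\]
They are ground states if $m=0$ and excited states otherwise. Fix $r_1>3/2$, let $\|f\|_{L^2_{\rm loc}}=\|\wei{x}^{-r_1}f\|_2$, and put
\[
\dist_{m,n}(t)=\min_{\theta}\|\psi(t)-e^{i\theta}Q_{m,n}\|_{L^2_{\rm loc}} .
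\]
We ask how fast a small solution approaches one of these states, and which data lead to which family.

The known results depend on the number of eigenvalues. For one eigenvalue see \cite{SW1,PW,GNT}. With more eigenvalues, the discrete modes lose energy to radiation by the nonlinear Fermi golden rule \cite{Si,BP,SW2}.

For two eigenvalues with $e_0<2e_1$, small localized solutions are classified in \cite{TY3,SW3}. The bounds in \cite{TY3} are $t^{-1/2}$ for convergence to a bound state and $t^{-6/11}$ for convergence to zero. The rate $t^{-3/2}$ is expected there for the excited state and for zero. Solutions with particular rates are constructed in \cite{TY1,TY2}.

For three or more eigenvalues satisfying resonance conditions, Tsai \cite{T} treats data whose ground state component is not too small. Nakanishi, Phan and Tsai \cite[Theorem 1.1]{NPT} assume $e_0<2e_1<4e_2$ and consider data with $\|\psi_0-n\phi_1\|_{H^1\cap L^1}\le n^{1+s}$, $0<s\le\frac1{10}$. They prove
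\begin{equation}\label{NPT}
\limsup_{t\to\infty}\,t^{1/2}\dist_{m,n_+}(t)\le C_0/n\qquad\text{for some } m\in\{0,1\},\ n_+\sim n .
\end{equation}
Their analysis stops when a solution that has left one excited state arrives near another.

For a generic spectrum, Cuccagna and Maeda \cite{CM1,CM2,CM3} prove under the Fermi golden rule that every small $H^1$ solution resolves into one bound state and a free wave. They give no rate, and they suggest in \cite{CM1} that the data converging to excited states lie on manifolds. Slower rates due to higher order resonances are obtained by Gang and Sigal \cite{GaS} near a trapped soliton. For Klein--Gordon equations with several eigenvalues, Lei, Liu and Yang \cite{LLY} obtain the rate of decay to zero, with a matching lower bound when the slowest mode dominates initially.

In this paper we replace \eqref{NPT} by a classification of rates which holds for all small data in $H^1\cap L^1$, for every limit state, and for resonances of any order.

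\bigskip
To state the assumptions, define
\[
N_{mk}=\Big\lceil \frac{|e_m|}{e_k-e_m}\Big\rceil\ge2\quad(m<k),\qquad N=\max_{m<k}N_{mk}.
\]
For $\al\in\Z^{I}$ and $z\in\C^I$ let $|\al|=\sum|\al_j|$, $\om_\al=\sum\al_je_j$ and $z^\al=\prod_{\al_j>0}z_j^{\al_j}\prod_{\al_j<0}\bar z_j^{-\al_j}$. The unit vectors are denoted $\be_j$. Let
\[
\cB=\Big\{\al:\sum\al_j=1,\ |\al|\le2N-1\Big\},\quad \cA=\{\al\in\cB:\om_\al\ge0\},\quad \rho(z)=\Big(\sum_{\al\in\cA}|z^\al|^2\Big)^{1/2}.
\]

\noindent{\bf Assumption A0.} $H_0$ has exactly $K+1\ge2$ eigenvalues, and they are simple.

\noindent{\bf Assumption A1.} $|V(x)|\lec\wei{x}^{-3-s}$ for some $s>0$. Zero is neither an eigenvalue nor a resonance of $H_0$.

\noindent{\bf Assumption A2.} No-resonance condition. If $\sum\mu_j=0$ and $0<|\mu|\le4N-2$, then $\om_\mu\ne0$.

\medskip
Let $P_c$ be the continuous spectral projection of $H_0$. Put $\Pi_\al=1-P_c$ for $\al\in\cA$, and $\Pi_\al=1$ for $\al\in\cB\setminus\cA$. Starting from $\varphi_{\be_j}=\phi_j$, define for the other $\al\in\cB$, by induction on $|\al|$,
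\begin{equation}\label{rec}
c_\al=\kappa\sum\varphi_{\al^1}\varphi_{\al^2}\varphi_{\al^3},\qquad \varphi_\al=-(H_0-\om_\al)^{-1}\Pi_\al c_\al .
\end{equation}
The sum is over the triples in $\cB$ with $z^{\al^1}\overline{z^{\al^2}}z^{\al^3}\equiv z^\al$. For $\al\in\cA$ let
\[
G_\al=P_cc_\al,\qquad \Gamma_\al=\Im\big(G_\al,(H_0-\om_\al-i0)^{-1}G_\al\big)\ge0 .
\]

\noindent{\bf Assumption A3.} Fermi golden rule. There is $\gamma_0>0$ such that $\sum_{\cA}\Gamma_\al|z^\al|^2\ge\gamma_0\rho(z)^2$ for $|z|\le1$.

\medskip
Assumption A3 holds if $\Gamma_\al>0$ for those $\al\in\cA$ whose vector $(|\al_j|)_j$ is minimal. Thus A0--A3 follow from the assumptions of \cite{CM2} for the cubic nonlinearity. The main theorem is the following.

\begin{theorem}\label{main}
Assume A0--A3. There are $\e_0,C_0>0$ with the following property. If $\psi_0\in H^1\cap L^1$ and $\|\psi_0\|_{H^1}<\e_0$, then there are $m\in I$ and $n_+\ge0$ for which exactly one of the following holds.
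\begin{itemize}
\item[\rm(i)] $\dist_{m,n_+}(t)=O(t^{-3/2})$ as $t\to\infty$.
\item[\rm(ii)] $n_+>0$, and there is $k>m$ such that, with $d=N_{mk}$ and for all large $t$,
\begin{equation}\label{rate}
\frac1{C_0\,n_+}\,t^{-\frac1{2d-2}}\le\dist_{m,n_+}(t)\le\frac{C_0}{n_+}\,t^{-\frac1{2d-2}} .
\end{equation}
\end{itemize}
The upper bounds hold with a continuous choice of the phase $\theta(t)$.
\end{theorem}

The $L^1$-norm need not be small. If the limit is zero or a highest excited state, then (i) holds, as expected in \cite{TY3}. No exponent can be removed from (ii):

\begin{theorem}\label{sharp}
Assume A0--A3. For all $m<k$ and all small $n>0$, there are data as in Theorem \ref{main} which satisfy \eqref{rate} with this $m$, with $d=N_{mk}$, and with $n_+$ arbitrarily close to $n$.
\end{theorem}

For example, let $(e_0,e_1,e_2)$ be close to $(-1,-0.6,-0.25)$. Then ground states are approached at the rates $t^{-1/4}$, $t^{-1/2}$ and $O(t^{-3/2})$, and at no other rate.

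Let $\cM_m$ be the set of $\psi_0\in H^1$ with $\|\psi_0\|_{H^1}<\e_0$ such that $\dist_{m,n}(t)\to0$ for some $n>0$.

\begin{theorem}\label{mfd}
Assume A0--A3. Then $\cM_0$ is open in $H^1$. If $m\ge1$ and $e_{m-1}<2e_m$, then $\cM_m$ is an embedded Lipschitz submanifold of $H^1$ of real codimension $2m$.
\end{theorem}

For $K\ge3$, no Fermi golden rule among the modes $2,\dots,K$ is assumed in \cite{NPT}. None is needed below the second excited energy.

\begin{theorem}\label{low}
Assume A0, A1, $K\ge2$, $e_0<2e_1<4e_2$, A2 with $N$ replaced by $2$, and
\begin{equation}\label{cubicFGR}
\Im\big(\phi_m\phi_k^2,(H_0+e_m-2e_k-i0)^{-1}P_c\phi_m\phi_k^2\big)>0\qquad(m\le1,\ k>m).
\end{equation}
Fix $e_*\in(e_1,e_2)$. Then Theorems \ref{main}--\ref{mfd} hold within the set of data with $2\cE[\psi_0]<e_*\|\psi_0\|_2^2$, with $m\in\{0,1\}$, $d=2$ and $n_+\sim\|\psi_0\|_2$.
\end{theorem}

The potentials and data of \cite{NPT} satisfy these conditions. So Theorem \ref{low} contains \eqref{NPT}, and shows that the alternative $m=1$ occurs exactly on a manifold of codimension two.

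We do not prove that $\cM_m$ is a manifold when $e_{m-1}\ge2e_m$. In that case the existence half of the argument in \S7 still works, but the uniqueness half does not. Theorems \ref{main} and \ref{sharp} have no such restriction.

\bigskip
The proof does not follow the solution from one bound state to the next. It is organized as follows.

In \S2 we collect linear estimates.

In \S3 we construct a version of the refined profile of \cite{CM2} and use the modulation equation of \cite{CM3}. We then construct an approximate action for each mode, whose derivative is given by the Fermi golden rule up to small quadratic errors.

In \S4 we integrate these errors over $[t,\infty)$ and bound the effect of the entire past by one function $B(t)$.

In \S5 we prove Theorem \ref{main}. The key is a gap property: a solution which is much slower than one rate of the list cannot be faster than the next one. The use of partial sums of actions, based on the signs of resonant indices, has a counterpart in \cite{LLY}.

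In \S6 we prove Theorem \ref{sharp} by topological shooting, a method used for unstable solitons in \cite{CMM}.

In \S7 we prove Theorem \ref{mfd} with invariant cones as in \cite{BJ}. Related manifolds are constructed in \cite{TY2,JLSX,MY}.

In \S8 we prove Theorem \ref{low}.

\medskip
Throughout, $\e$ is a sufficiently small constant and $\de=\e^{1/2}$. We take $\e_0\ll\e$, so that all solutions considered satisfy $\sup_t\|\psi(t)\|_{H^1}\le\e$. Unless stated otherwise, the constants $c,C$ and those in $\lec$ and $O$ depend only on $V$ and $r_1$. Constants in $O_\psi$ may also depend on $\e$ and on the solution.

\section{Linear analysis}

Let $U(t)=e^{-itH_0}P_c$. Goldberg and Schlag \cite{GoS} proved that A1 implies $\|U(t)\|_{L^1\to L^\infty}\lec|t|^{-3/2}$. As in \cite{TY3}, we measure the radiation in $L^4$ and in a weaker norm. Let
\[
W=L^4+L^\infty\subset L^2_{\rm loc},\qquad W_*=L^{4/3}\cap L^1,\qquad \chi(\tau)=\min(\tau^{-3/4},\tau^{-3/2}).
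\]

\begin{lemma}\label{lin}
We have $\|U(t)f\|_4\lec|t|^{-3/4}\|f\|_{4/3}$, $\|U(t)f\|_W\lec\chi(|t|)\|f\|_{W_*}$, and
\[
\|Uf\|_{L^2_tW}+\|Uf\|_{L^4_tL^4}+\|Uf\|_{L^\infty_tL^4}\lec\|f\|_{H^1}.
\]
Moreover $\|U(t)f\|_4\to0$ as $t\to\infty$ for $f\in H^1$.
\end{lemma}

\begin{proof}
The first two bounds follow by interpolation with $L^2$. By the $TT^*$ argument they bound $Uf$ in $L^{8/3}_tL^4$ and in $L^2_tW$. The $L^\infty_tL^4$ bound holds because $U(t)$ is uniformly bounded on $H^1$. Interpolation gives the $L^4_tL^4$ bound, and density gives the limit.
\end{proof}

All convolution kernels in time are supported in $\tau>0$. The Hardy--Littlewood--Sobolev inequality, and an optimal splitting of the kernel, give
\begin{equation}\label{HLS}
\|\tau^{-3/4}*q\|_4\lec\|q\|_2,\qquad \|\tau^{-3/4}*q\|_\infty^2\lec\|q\|_\infty\|q\|_2 .
\end{equation}
For $q\ge0$ write $q^*(t)=\sup_{s\ge t}q(s)$. If $q$ is bounded and $0<a\le3/2$, iteration shows that
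\begin{equation}\label{iter}
q^*(t)\le At^{-a}+\tfrac1{16}q^*(t/4)\ \text{ for large }t\quad\Longrightarrow\quad\limsup t^aq(t)\le2A .
\end{equation}

Finally let $Y=\wei{x}^{-2}H^2$, an algebra contained in $L^1\cap L^\infty$. For $\om<0$, the operator $H_0-\om:Y\to\wei{x}^{-2}L^2$ is a compact perturbation of the isomorphism $-\Delta-\om$. It is therefore Fredholm of index zero, and invertible unless $\om$ is an eigenvalue.

\section{Equations and main terms}

\subsection{The profile}

\begin{lemma}\label{mono}
Let $|z|\le1$, and let $a\ge b$ be the two largest of the $|z_j|$. Then $\rho\gec a^{N-1}b^N$. If $\sum\al_j=\pm1$ and $|\al|\ge2N+1$, then $|z^\al|\lec|z|^2\rho$. If $\sum\mu_j=0$ and $|\mu|\ge4N$, then $|z^\mu|\lec|z|^2\rho^2$.
\end{lemma}

\begin{proof}
The first claim holds since $N\be_k-(N-1)\be_m\in\cA$ for $m<k$. Next, $|\al_j|\le(|\al|+1)/2$ and $|\mu_j|\le|\mu|/2$ for all $j$. Hence $|z^\al|\le a^{N+1}b^N$ and $|z^\mu|\le(ab)^{2N}$.
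\end{proof}

Write $f=(|z_j|^2)_{j\in I}$ and $\cE'(\psi)=H_0\psi+\kappa|\psi|^2\psi$. Let $D$ be the real derivative in $z$, and let $\Theta_j=iz_j\be_j$ be the vector field which rotates $z_j$. The next lemma adapts the construction of \cite{CM2}.

\begin{lemma}\label{prof}
Near $f=0$ there are analytic functions $\varpi_j(f)\in\R$ and real-valued $\Phi_\al(f)\in\Pi_\al Y$, $\al\in\cB$, with $\varpi_j(0)=e_j$ and $\Phi_\al(0)=\varphi_\al$, such that
\[
\Phi(z)=\sum_{\cB}z^\al\Phi_\al(f),\qquad X=-\sum_j\varpi_j\Theta_j
\]
satisfy
\begin{equation}\label{Phi}
\cE'(\Phi)=iD\Phi\,X+\cR,\qquad \cR=\sum_{\al\in\cA}z^\al P_cC_\al(f)+\sum_{\al\notin\cB}z^\al C_\al(f).
\end{equation}
The last sum is finite and its indices satisfy $\sum\al_j=1$. The $C_\al$ are analytic with values in $Y$, and $P_cC_\al(0)=G_\al$ for $\al\in\cA$. Moreover $\Phi(ne^{i\theta}\be_m)=e^{i\theta}Q_{m,n}$.
\end{lemma}

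\begin{proof}
Expand $\kappa|\Phi|^2\Phi=\sum z^\al C_\al$, where each $C_\al$ is a polynomial in $f$ and the $\Phi_{\al'}$. Since $iD\Phi\,X=\sum(\al\cdot\varpi)z^\al\Phi_\al$, it suffices to solve
\[
(H_0-\al\cdot\varpi)\Phi_\al+\Pi_\al C_\al=0\quad(\al\in\cB),\qquad(\phi_j,\Phi_{\be_j})=1 .
\]
At $f=0$, $C_\al$ involves only the $\Phi_{\al'}$ with $|\al'|<|\al|$, and \eqref{rec} is a solution. The linearization there is block triangular. For $\al=\be_j$ the diagonal block is $(\varphi,\lambda)\mapsto(H_0-e_j)\varphi-\lambda\phi_j$ with $\varphi\perp\phi_j$, which is invertible. The other diagonal blocks are $H_0-\om_\al$ on $\Pi_\al Y$, which are invertible by A2. The implicit function theorem applies. The last claim holds because $\cR=0$ on each coordinate axis.
\end{proof}

In particular $\Phi=\sum z_j\phi_j+O_Y(|z|^3)$ and $\cR=O_Y(|z|^3)$. By Lemma \ref{mono},
\begin{equation}\label{R}
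\cR=\sum_\cA z^\al G_\al+O_Y(|z|^2\rho),\qquad D\cR\,\Theta_j=\sum_\cA i\al_jz^\al G_\al+O_Y(|z|^2\rho).
\end{equation}

\subsection{Coordinates}

Let $\wei{\cdot,\cdot}=\Re(\cdot,\cdot)$ and let $S\subset I$. By the implicit function theorem, every small $\psi$ can be written uniquely, with $z$ small, as
\begin{equation}\label{dec}
\psi=\Phi(z)+\eta,\qquad z\in\C^S,\qquad\wei{i\eta,D\Phi(z)w}=0\quad\text{for all }w\in\C^S .
\end{equation}
The map $\psi\mapsto z$ is smooth on small balls of $W$ and of $H^{-1}$, so $z(t)$ is $C^1$ along a solution. We take $S=I$ except in one step of \S5.3. In that case, with $\xi=P_c\eta$, the orthogonality condition gives
\begin{equation}\label{xi}
\eta=\xi+\pi(z)\xi .
\end{equation}
Here $\pi(z):W\to(1-P_c)L^2$ is real-linear, smooth in $z$, and $O(|z|^2)$. Thus $(z,\xi)$ are smooth coordinates near $0$ in $H^1$, as in \cite{GNT}.

Let $v=\dot z-X(z)$ and $\ell=\|\eta\|_W$. By \eqref{Phi},
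\begin{equation}\label{eta}
i\partial_t\eta=\cE''(\Phi)\eta+\cR-iD\Phi\,v+\cN,\qquad|\cN|\lec|\Phi||\eta|^2+|\eta|^3 .
\end{equation}
Define a closed 2-form and a 1-form on $\C^I$ by
\[
\Omega(v,w)=\wei{iD\Phi\,v,D\Phi\,w},\qquad\beta(w)=\wei{\cR,D\Phi\,w}.
\]
Since $G_\al\perp\phi_j$, we have $\beta=O(|z|^2\rho)$. For a constant $w\in\C^S$, differentiating \eqref{dec} in $t$ and \eqref{Phi} in the direction $w$ gives
\begin{align*}
\wei{i\partial_t\eta,D\Phi\,w}&=-\wei{i\eta,D^2\Phi(X+v,w)},\\
\wei{\cE''(\Phi)\eta,D\Phi\,w}&=-\wei{i\eta,D^2\Phi(X,w)}+\wei{\eta,D\cR\,w}.
\end{align*}
Pairing \eqref{eta} with $D\Phi\,w$, we obtain
\begin{equation}\label{mod}
\Omega(v,w)-\beta(w)=\wei{\eta,D\cR\,w}+\wei{i\eta,D^2\Phi(v,w)}+\wei{\cN,D\Phi\,w}\qquad(w\in\C^S).
\end{equation}
As $\Omega$ is nondegenerate on $\C^S$,
\begin{equation}\label{v}
|v|\lec\e^2\rho+\big\|D\cR|_{\C^S}\big\|\,\ell+\e\ell^2\lec\e^2(\rho+\ell).
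\end{equation}

\subsection{Approximate actions}

The derivative of $|z_j|^2$ contains terms which are linear in $\rho$ and $\eta$, and these need not be integrable in time. The next lemma removes them.

\begin{lemma}\label{act}
There are real analytic functions $I_j(f)=\frac12f_j(1+O(|f|))$ and $J_j(z)=I_j(f)+O(|z|^2|z_j|\rho)$ such that, for every $S$ and $j\in S$,
\begin{equation}\label{dJ}
\frac d{dt}J_j(z)=\wei{\eta,D\cR\,\Theta_j}+O\big(\e^2\rho(\rho+|v|)+\e|z_j|\ell(\ell+|v|)\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $L$ denote the Lie derivative. We say that a complex form $\sigma$ has type $\mu\in\Z^I$ if $L_{\Theta_j}\sigma=i\mu_j\sigma$ for all $j$. An analytic function of type $\mu$ is $O(|z^\mu|)$. The forms $\Omega$ and $\beta$ are finite sums of components $\Omega_\mu$, $\beta_\mu$ of types $\mu$ with $\sum\mu_j=0$. Since $\rho$ is rotation invariant, $\beta_\mu=O(|z|^2\rho)$. We distinguish three ranges of $\mu$.

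First let $\mu=0$. We have $\beta_0=0$, because $P_cC_\al\perp\Pi_\al Y$ for $\al\in\cA$. With $\Psi_\al=z^\al\Phi_\al(f)$,
\[
\Omega_0(v,\Theta_j)=\sum_\cB\wei{iD\Psi_\al\,v,i\al_j\Psi_\al}=dI_j(v),\qquad I_j:=\frac12\sum_\cB\al_j\|\Psi_\al\|_2^2 .
\]

Next let $0<|\mu|\le4N-2$. By \eqref{Phi}, $\iota_X\Omega=d(\cE\circ\Phi)-\beta$. Since $X$ is rotation invariant, $L_X\Omega_\mu=-d\beta_\mu$. On forms of type $\mu$,
\[
L_X\sigma=-i(\mu\cdot\varpi)\sigma-\sum_jd\varpi_j\wedge\iota_{\Theta_j}\sigma .
\]
This is a pointwise linear operator equal to $-i\om_\mu+O(|z|^2)$, and it is invertible by A2. Put $\gamma_\mu=-L_X^{-1}\beta_\mu=O(|z|^2\rho)$. As $L_X$ commutes with $d$, we get $\Omega_\mu=d\gamma_\mu$. Let $\gamma$ be the sum of these $\gamma_\mu$. It is a real form.

Finally let $\Omega^\sharp$ and $\beta^\sharp$ be the sums of the components with $|\mu|\ge4N$. The function $\beta_\mu(\Theta_j)$ has type $\mu$, and the coefficients of $\iota_{\Theta_j}\Omega_\mu$ have types $\mu\pm\be_l$. By Lemma \ref{mono},
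\[
\beta^\sharp(\Theta_j)=O(|z|^2\rho^2),\qquad\Omega^\sharp(v,\Theta_j)=O(|z|^2\rho|v|).
\]

Set $J_j=I_j+\gamma(\Theta_j)$. From $\Omega=\Omega_0+d\gamma+\Omega^\sharp$, Cartan's formula and $[X,\Theta_j]=0$,
\[
dJ_j(v)=\Omega(v,\Theta_j)-\Omega^\sharp(v,\Theta_j)+(L_{\Theta_j}\gamma)(v),\qquad dJ_j(X)=-\beta(\Theta_j)+\beta^\sharp(\Theta_j).
\]
Here $L_{\Theta_j}\gamma=\sum i\mu_j\gamma_\mu=O(|z|^2\rho)$. Add the two identities and use \eqref{mod} with $w=\Theta_j$.
\end{proof}

\subsection{Normal form}

From now on we translate time so that the data are given at a time $t_0\ge1/\e$. Functions of time are extended by zero to $t<t_0$. Let $\rho=\rho(z(t))$ and $u=\|\eta\|_4$. Let $\ell_0(t)$ and $u_0(t)$ be the norms of $U(t-t_0)\xi(t_0)$ in $W$ and in $L^4$. Put
\[
h=\rho+\ell+u^2,\qquad h_0=\ell_0+u_0^2+\rho(t_0)1_{[t_0,t_0+1/\e]},\qquad\chi_\e=(\de+1_{\tau>1/\e})\chi .
\]
Note that $h\lec\e$, $\|h_0\|_{L^2_t}\lec\e$ and $\|\chi_\e\|_1\lec\de$.

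\begin{lemma}\label{NF}
We have
\begin{equation}\label{disp}
u\lec u_0+\tau^{-3/4}*h,\qquad\ell\lec\ell_0+\chi*(\rho+\e h).
\end{equation}
There are real functions $\cJ_j(z)=J_j(z)+O(\rho^2)$ such that
\begin{equation}\label{nf}
\frac d{dt}\cJ_j=-\sum_\cA\al_j\Gamma_\al|z^\al|^2+O(g),\qquad g:=\rho\,(h_0+\chi_\e*h)+\de h^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\|\cN\|_{W_*}\lec\e u^2+\|\eta\|_2u^2+u^3\lec\e u^2$. Hence \eqref{eta}, \eqref{R} and \eqref{v} give
\begin{equation}\label{xieq}
i\partial_t\xi=H_0\xi+\sum_\cA z^\al G_\al+O_{W_*}(\e h).
\end{equation}
Now \eqref{disp} follows from Duhamel's formula, Lemma \ref{lin} and \eqref{xi}.

By \eqref{v}, $\frac d{dt}z^\al=-i\om_\al z^\al+O(\e^2h)$. So for $0<\tau\le1/\e$,
\[
|z^\al(t-\tau)-e^{i\om_\al\tau}z^\al(t)|\lec\e^2\int_{t-1/\e}^th+\rho(t_0)1_{t\le t_0+1/\e}\lec\chi_\e*h+h_0 ,
\]
because $\e^2\le\de\chi$ on $(0,1/\e]$. For $\tau>1/\e$ we bound the same difference by $\rho(t-\tau)+\rho(t)$. Inserting this into Duhamel's formula gives
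\[
\xi=-i\sum_\cA z^\al\xi_\al+O_W(h_0+\chi_\e*h+\de\rho),\qquad\xi_\al=\int_0^\infty e^{i\om_\al\tau}U(\tau)G_\al\,d\tau\in W .
\]
With \eqref{dJ}, \eqref{R} and \eqref{xi}, this yields
\[
\frac d{dt}J_j=-\sum_{\al,\al'\in\cA}\al_j\Re\big[\,\overline{z^{\al'}}z^\al(\xi_{\al'},G_\al)\big]+O(g).
\]
For $\al=\al'$ we have $\Re(\xi_\al,G_\al)=\Gamma_\al$, since $\xi_\al=-i(H_0-\om_\al-i0)^{-1}G_\al$. For $\al\ne\al'$ we have $\om_\al\ne\om_{\al'}$ by A2, and
\[
\overline{z^{\al'}}z^\al=\frac d{dt}\,\frac{\overline{z^{\al'}}z^\al}{i(\om_{\al'}-\om_\al)}+O(\e^2h^2).
\]
Moving these derivatives to the left side defines $\cJ_j$.
\end{proof}

When $m\in I$ is fixed we write $z'=(z_j)_{j\ne m}=(z_{<m},z_{>m})$ and $F=|z'|^2$. Since $\rho\lec|z|^2|z'|$,
\begin{equation}\label{Jsize}
\cJ_j=\tfrac12|z_j|^2+O(\e^2F)\quad(j\ne m),\qquad\cJ_m=I_m(|z_m|^2\be_m)+O(F+|z_m|\rho).
\end{equation}

\section{Estimates for all time}

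In this section the data are only assumed to be small in $H^1$. Fix $T\in[t_0,\infty]$, and let $\|q\|$ be the norm in $L^2(t_0,T)$. For $t_0\le t\le T$ define
\[
[q](t)=\sup_{t_0\le s\le t}(s/t)^{3/4}\|q\|_{L^2(s,T)},\qquad P(t)=\int_t^T\rho^2,\qquad B=[\rho]^2+\de^{-2}[h_0]^2 .
\]
The function $[q]$ is nonincreasing, while $t^{3/4}[q]$ is nondecreasing. Also $P\le B$. If $T=\infty$ and $q\in L^2$, then $[q]\to0$.

\begin{proposition}\label{glob}
{\rm(i)} $\|h\|\lec\|\rho\|+\|h_0\|\lec\e$, and $\int_{t_0}^Tg\lec\|\rho\|\|h_0\|+\de(\|\rho\|^2+\|h_0\|^2)$.

{\rm(ii)} For $t_0\le t\le T$ we have $[h]^2\lec B$, \ $\int_t^Tg\lec\de B(t)$, \ and $u^2\lec u_0^2+\e[h]$.

{\rm(iii)} As $t\to\infty$, $u\to0$, each $|z_j|$ converges, and at most one of the limits is nonzero.
\end{proposition}

Part (iii) is the selection statement of \cite{CM1,CM2}, under our assumptions.

\begin{proof}
(i) Let $T<\infty$. By \eqref{disp} and \eqref{HLS}, $\|h\|\lec\|h_0\|+\|\rho\|+\|h\|^2$. Summing \eqref{nf} over $j$ and using A3,
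\[
\|\rho\|^2\lec\e^2+\int_{t_0}^Tg,\qquad\int_{t_0}^Tg\lec\|\rho\|\|h_0\|+\de\|h\|^2 .
\]
Hence $\|h\|\lec\e+\|h\|^2$, and $\|h\|\lec\e$ by continuity in $T$. This proves (i), also for $T=\infty$.

(ii) Let $q\ge0$. Apply the Cauchy--Schwarz inequality on the intervals $[s,2s]$ with $s=2^it_0\le t$, and use $\|q\|_{L^2(s,T)}\le\min\{\|q\|,(t/s)^{3/4}[q](t)\}$. This gives
\begin{equation}\label{past}
\int_{t_0}^tq\lec\min\Big\{t_0^{-1/4}t^{3/4}[q](t),\ \big(t\,\|q\|\,[q](t)\big)^{1/2}\Big\}.
\end{equation}
We split each convolution at the source time $s=t/2$. For $s\le t/2$ and $t'\ge t$, we have $t'-s\ge t'/2$. So for $\tilde\chi=\chi$ or $\chi_\e$, \eqref{past} and \eqref{HLS} give
\[
\|\tilde\chi*q\|_{L^2(t,T)}\lec(\|\tilde\chi\|_1+t_0^{-1/2})[q],\qquad\|\tau^{-3/4}*h\|_{L^4(t,T)}^2\lec\e[h].
\]
Thus $\|h\|_{L^2(t,T)}\lec[h_0]+[\rho]+\e[h]$ by \eqref{disp}. The right side times $t^{3/4}$ is nondecreasing, so $[h]\lec[h_0]+[\rho]$. Since $t_0^{-1/2}\le\de$, we also get $\int_t^Tg\lec[\rho][h_0]+\de[h]^2\lec\de B$.

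The same splitting gives the pointwise bounds
\begin{equation}\label{pt}
\begin{split}
(\tilde\chi*q)(t)&\lec\|\tilde\chi\|_1\,q^*(t/2)+t^{-3/2}\int_{t_0}^tq,\\
u(t)^2&\lec u_0(t)^2+h^*(t/2)\|h\|_{L^2(t/2,t)}+t^{-3/2}\Big(\int_{t_0}^th\Big)^2 .
\end{split}
\end{equation}
With \eqref{past}, the second one gives $u^2\lec u_0^2+\e[h]$.

(iii) Take $T=\infty$. Then $u\to0$ by (ii) and Lemma \ref{lin}. The function $\rho$ is Lipschitz and square integrable, so $\rho\to0$. By \eqref{nf} and (i), each $\cJ_j$ converges. Hence each $I_j(f)$ converges, and so does $f$. By Lemma \ref{mono}, the second largest $|z_j|$ tends to zero.
\end{proof}

The next lemma gives stability of the $m$-th family under a final condition on the lower modes.

\begin{lemma}\label{stab}
Let $m\in I$ and $T\le\infty$. Suppose that $z_{<m}(T)=0$, as a limit if $T=\infty$. Let $\sigma=|z_{>m}(t_0)|+\|\ell_0+u_0^2\|_{L^2(t_0,\infty)}$. Then
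\[
\|h\|+\sup_{t_0\le t\le T}\Big(|z'(t)|+\big||z_m(t)|-|z_m(t_0)|\big|\Big)\lec\sigma .
\]
\end{lemma}

\begin{proof}
Let $\Lambda=\sum_j(e_j-e_m)\cJ_j$. By \eqref{Jsize}, $\Lambda(T)\ge0$. For $\al\in\cA$ we have $\sum_j(e_j-e_m)\al_j=\om_\al-e_m\ge|e_m|$. So \eqref{nf}, A3 and Proposition \ref{glob}(i) give
\[
c\|\rho\|^2-C\|h_0\|^2\le\Lambda(t_0)-\Lambda(T)\le C|z_{>m}(t_0)|^2-c|z_{<m}(t_0)|^2 .
\]
Also $\|h_0\|\lec\sigma+\e|z_{<m}(t_0)|$. Hence $|z_{<m}(t_0)|+\|h_0\|+\|h\|\lec\sigma$, and every $\cJ_j$ varies by $O(\sigma^2)$. Now \eqref{Jsize} gives $|z'|\lec\sigma$. For $a=|z_m(t)|$ and $a_0=|z_m(t_0)|$ it gives $|a^2-a_0^2|\lec\sigma^2+\sigma(a+a_0)$, so $|a-a_0|\lec\sigma$.
\end{proof}

\section{Converging to a bound state}

\subsection{Reduced inequalities}

Fix $m$. For an integer $d\ge1$ let
\[
F_d=\sum_{k>m,\ N_{mk}\le d}|z_k|^2,\qquad d^+=\min\{N_{mk}:k>m,\ N_{mk}>d\}.
\]
Thus $F_1=0$. If the set defining $d^+$ is empty, we say that $d^+$ does not exist, and we omit the terms containing it.

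\begin{lemma}\label{red}
Suppose that $z_{<m}(T)=0$ and that, for some $n>0$ and $t_1\ge t_0$,
\begin{equation}\label{near}
n/2\le|z_m|\le2n,\qquad|z'|\le\de n\qquad\text{on }[t_1,T].
\end{equation}
Then for $d\ge1$ and $t_1\le s\le t\le t'\le T$,
\begin{align}
F(t)&\lec F(T)+P(t)+\de B(t),\label{ra}\\
F_d(T)+P(t)-P(t')&\lec F_d(s)+\de B(s)+\de F(T)+n^{-2}\int_t^{t'}(n^2F)^{d^+},\label{rb}\\
(n^2F_d)^d&\lec n^2\rho^2 .\label{rc}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{ra}, sum \eqref{nf} over $j\ne m$ and use \eqref{Jsize} and Proposition \ref{glob}(ii). For \eqref{rc}, note that $N_{mk}\be_k-(N_{mk}-1)\be_m\in\cA$, so $n^2\rho^2\gec(n^2|z_k|^2)^{N_{mk}}$.

To prove \eqref{rb}, call $\al\in\cA$ \emph{ordered} if $\al_j\le0$ for $j<m$ and $\al_j\ge0$ for $j>m$. If $\al_j>0$ for some $j<m$, put $\tilde\al=\al-\be_j+\be_m$. If instead $\al_j<0$ for some $j>m$, put $\tilde\al=\al+\be_j-\be_m$. In both cases $|\tilde\al|\le|\al|$ and $\om_{\tilde\al}>\om_\al$, so $\tilde\al\in\cA$. Hence
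\begin{equation}\label{unord}
|z^\al|\le|z^{\tilde\al}|\,|z_j|/|z_m|\lec\de\rho\qquad\text{if $\al$ is not ordered.}
\end{equation}

Let
\[
\Lambda=\sum_{k>m,\ N_{mk}\le d}\cJ_k-\sum_{j<m}\cJ_j,\qquad a_\al=\sum_{k>m,\ N_{mk}\le d}\al_k-\sum_{j<m}\al_j .
\]
For ordered $\al$, $a_\al$ is a nonnegative integer. By \eqref{Jsize},
\[
\Lambda(s)\le\tfrac12F_d(s)+C\e^2F(s),\qquad\Lambda(T)\ge\tfrac12F_d(T)-C\e^2F(T).
\]
Integrating \eqref{nf} and using \eqref{unord} and \eqref{ra}, we get
\begin{equation}\label{rb1}
F_d(T)+\int_s^T\sum_{\al\text{ ordered},\ a_\al\ge1}\Gamma_\al|z^\al|^2\lec F_d(s)+\de B(s)+\de F(T).
\end{equation}

Now let $\al$ be ordered with $a_\al=0$. It is supported on $m$ and on indices $k>m$ with $N_{mk}>d$. Let $k$ be its largest index, and let $l=\sum_{j>m}\al_j$. Then $0\le\om_\al\le e_m+l(e_k-e_m)$, so $k>m$ and $l\ge N_{mk}\ge d^+$. Since $\al_m=1-l$,
\[
|z^\al|^2\lec n^{2l-2}F^l\le n^{-2}(n^2F)^{d^+}.
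\]
Together with A3, \eqref{unord} and \eqref{rb1}, this proves \eqref{rb}.
\end{proof}

The linearly unstable modes are those in $\cU=\{j:e_j\le2e_m\}$. Let $\zeta^2=\sum_{\cU}|z_j|^2$ and $\Lambda_u=\sum_\cU\cJ_j$.

\begin{lemma}\label{uns}
If $n/2\le|z_m|\le2n$, then
\[
\rho\lec n^2\zeta+F,\qquad\Lambda_u=\tfrac12\zeta^2+O(\e^2\zeta^2+F^2),\qquad\dot\Lambda_u\ge cn^4\zeta^2-C(F^2+g).
\]
\end{lemma}

\begin{proof}
The only $\al\in\cA$ for which $z^\al$ has degree less than two in $z'$ are $\al=2\be_m-\be_j$ with $j\in\cU$. For these $\Gamma_\al\ge\gamma_0$, by A3 with $z=s(\be_j+\be_m)$ and $s\to0$. The claims now follow from Lemmas \ref{act} and \ref{NF}.
\end{proof}

In the rest of this section the data are in $H^1\cap L^1$ and $T=\infty$. Then $h_0=O_\psi(t^{-3/2})$, so $[h_0]^2=O_\psi(t^{-3/2})$. By Proposition \ref{glob}(iii) there are $m$ and $n=n_+\ge0$ such that $|z_m|\to n$ and $z'\to0$.

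Suppose $n>0$. Then \eqref{near} holds for large $t_1$, with $F(T)=0$. For large $t$ we have $F+|\cJ_m(t)-\cJ_m(\infty)|\lec B$, and \eqref{Jsize} gives $\big||z_m|-n\big|\lec\rho+B/n$. Since $\|\Phi(z)-\Phi(w)\|_{L^2_{\rm loc}}\sim|z-w|$, we obtain
\begin{equation}\label{dist}
c|z'|-C\ell\le\dist_{m,n}\le\|\psi-e^{i\arg z_m}Q_{m,n}\|_{L^2_{\rm loc}}\lec|z'|+\ell+B/n .
\end{equation}
Theorem \ref{main} follows from \eqref{dist} and Propositions \ref{res} and \ref{rad} below.

\subsection{Resonance dominated solutions}

\begin{proposition}\label{res}
Suppose that $n>0$ and that $t^{3/2}P(t)$ is unbounded. Then there is $d\in\{N_{mk}:k>m\}$ such that, with $\varrho(t)=n^{-1}t^{-1/(2d-2)}$ and for large $t$,
\[
|z'|\sim\varrho,\qquad B\lec\varrho^2,\qquad\ell\lec\e\varrho .
\]
\end{proposition}

We need two lemmas. Under the hypotheses of the proposition let $p=n^2[\rho]^2$. Since $t^{3/2}p\to\infty$, we have $n^2B\le2p$ for large $t$. Define
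\[
\lambda_d=\limsup_{t\to\infty}\,t\,p(t)^{d-1},\qquad\text{so that }\lambda_1=\infty .
\]
Call $t$ a \emph{contact time} if $p(t)=n^2P(t)$. A maximum point $s$ of $s^{3/2}P(s)$ on $[t_0,t]$ is a contact time. It satisfies $p(t)=(s/t)^{3/2}p(s)$, and it tends to infinity with $t$. Hence each $\lambda_d$ is also the upper limit along contact times.

\begin{lemma}[Gap between rates]\label{gap}
There are constants $M,c>0$ such that, if $1\le d\le N$ and $\lambda_d>M$, then $d^+$ exists and $\lambda_{d^+}\ge c$.
\end{lemma}

\begin{proof}
Let $t$ be a large contact time with $tp(t)^{d-1}\ge M$. By \eqref{rc},
\[
\int_{t/2}^t(n^2F_d)^d\lec n^2P(t/2)\lec p(t).
\]
So there is $s\in[t/2,t]$ with $n^2F_d(s)\lec(p(t)/t)^{1/d}\le M^{-1/d}p(t)$. We also have $n^2B(s)\lec p(t)$, and $n^2F\lec p(t)$ on $[t,\infty)$ by \eqref{ra}. Thus \eqref{rb} gives, for $t'\ge t$,
\[
n^2P(t')\ge p(t)\big[1-CM^{-1/d}-C\de-Ct'p(t)^{d^+-1}\big].
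\]
Fix $M$ so that $CM^{-1/d}+C\de\le1/4$. If $d^+$ did not exist, this would contradict $P(t')\to0$. So $d^+$ exists. Take $t'=\max\{t,(4C)^{-1}p(t)^{1-d^+}\}$. Then $p(t')\ge p(t)/2$, and therefore $t'p(t')^{d^+-1}\ge c$.
\end{proof}

The second lemma turns a lower bound at one time into a lower bound at all later times. It will also be used in \S6, where $n$ need not equal $n_+$.

\begin{lemma}[Lower bound]\label{lower}
Let $2\le d\le N$, $b=1/(d-1)$, $M_1\ge1$ and $c_1>0$. Let $\de$ be small depending on $M_1,c_1$, and let $t_1$ be large depending on $M_1,\de$. Suppose that \eqref{near} holds with $T=\infty$, that $z'\to0$, and that
\[
n^2B(t)\le M_1t^{-b}\quad(t\ge t_1),\qquad n^2P(t_2)\ge c_1t_2^{-b}.
\]
Suppose also that either $t_2\ge2t_1$, or $t_2=t_1$ and $F_{d-1}(t_1)=0$. Then $n^2F(t)\ge c't^{-b}$ for $t\ge t_2$, where $c'>0$ depends only on $V$ and $c_1$.
\end{lemma}

\begin{proof}
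For each $t\ge t_2$ there is $s\in[\max(t_1,t/2),t]$ with $n^2F_{d-1}(s)\le\de t^{-b}$. This is trivial if $d=2$, and we take $s=t_1$ if $t<2t_1$. Otherwise \eqref{rc} gives $s\in[t/2,t]$ with $(n^2F_{d-1}(s))^{d-1}\lec M_1t^{-1-b}$. This suffices because $t_1$ is large.

Let $c_2\le c_1$ be small. We claim that, for $t\ge t_2$,
\[
n^2P(t)\ge c_2t^{-b}\quad\Longrightarrow\quad n^2P(2t)\ge c_2(2t)^{-b}.
\]
If not, there is $\tilde t\in[t,2t]$ with $n^2P(\tilde t)=c_2t^{-b}$. By \eqref{ra}, $n^2F\lec(c_2+\de M_1)t^{-b}$ on $[\tilde t,2t]$. Apply \eqref{rb} with $d-1$ in place of $d$, at the times $s\le\tilde t\le2t$. Since $(d-1)^+\ge d$ and $1-bd=-b$, we get
\[
c_2(1-2^{-b})\lec\de M_1+(c_2+\de M_1)^d .
\]
This is false if $c_2$ is small and $\de M_1\ll c_2$, which proves the claim.

By induction and monotonicity, $n^2P(t)\ge\frac12c_2t^{-b}$ for all $t\ge t_2$. Finally, \eqref{rb} with $d=N$ gives $P\lec F+\de B$, and the lemma follows.
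\end{proof}

\begin{proof}[Proof of Proposition \ref{res}]
Start from $d=1$, and replace $d$ by $d^+$ as long as $\lambda_d>M$. By Lemma \ref{gap}, this process ends at some $d\in\{N_{mk}:k>m\}$ with $c\le\lambda_d\le M$. The upper bound gives $F\lec B\lec\varrho^2$ for large $t$. The lower bound provides arbitrarily large contact times $t_2$ to which Lemma \ref{lower} applies, with $M_1$ and $c_1$ depending only on $V$. Hence $|z'|\sim\varrho$.

For large $t$ we now have $\rho\lec\e^2\varrho$, and $u^2\lec\e\varrho$ by Proposition \ref{glob}(ii). Since $\int_{t_0}^th\lec t^{1/2}$, \eqref{disp} and \eqref{pt} give $\ell^*(t)\lec\e\varrho(t)+\e\ell^*(t/2)$ for large $t$. By \eqref{iter}, $\ell\lec\e\varrho$ for large $t$.
\end{proof}

\subsection{Radiation dominated solutions}

\begin{proposition}\label{rad}
If $n>0$ and $t^{3/2}P(t)$ is bounded, then $|z'|+\ell+B=O_\psi(t^{-3/2})$. If $n=0$, then $|z|+\ell=O_\psi(t^{-3/2})$.
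\end{proposition}

\begin{proof}
When $n=0$ we use the conventions $z'=z$, $F=|z|^2$ and $\cU=\emptyset$.

\medskip\noindent{\bf Step 1:} $F+B=O_\psi(t^{-3/2})$. For $n>0$ this follows from the hypothesis and \eqref{ra}. For $n=0$, multiply \eqref{nf} by $e_j-e_K/2<0$, sum over $j$, and integrate over $[t,\infty)$:
\[
\sum_j|e_j-e_K/2|\,\cJ_j(t)+\int_t^\infty\sum_\cA(\om_\al+|e_K|/2)\Gamma_\al|z^\al|^2\lec\de B(t).
\]
Thus $F+P\lec\de B$. It follows that $[\rho]^2\lec\de B$, and hence $B\lec\de^{-2}[h_0]^2$.

\medskip\noindent{\bf Step 2:} $h=O_\psi(t^{-3/2})$. By Step 1 and \eqref{past}, $h$ is integrable. So \eqref{disp} and \eqref{pt} give, for large $t$,
\[
u^2+\ell\lec O_\psi(t^{-3/2})+\rho^*(t/2)+\e h^*(t/2),\qquad g\lec O_\psi(t^{-3})+\de h^*(t/2)^2 .
\]
If $n>0$, Lemma \ref{uns} gives $\dot\Lambda_u\ge cn^4\Lambda_u-C(F^2+g)$. Since $\Lambda_u$ is bounded, this forces $n^4\Lambda_u\lec(F^2+g)^*$. Using Lemma \ref{uns} again, we get $\rho^2\lec(F^2+g)^*$. This bound is trivial if $n=0$. Altogether
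\[
h^*(t)\le O_\psi(t^{-3/2})+C\de^{1/2}h^*(t/4),
\]
and \eqref{iter} applies. In particular $\zeta=O_\psi(t^{-3/2})$, since $n^2\zeta\lec\rho$.

\medskip\noindent{\bf Step 3:} the remaining modes. Decompose $\psi=\Phi(\tilde z)+\tilde\eta$ as in \eqref{dec} with $S=I\setminus\cU$, and mark the corresponding quantities with tildes. The solution is within $O(\zeta+\ell)$ of $\Phi((z_j)_{j\in S})$ in $W$. Therefore
\[
|\tilde z-z|+\tilde\ell\lec\zeta+\ell=O_\psi(t^{-3/2}).
\]
Let $y=|\tilde z'|$, so that $y^2=O_\psi(t^{-3/2})$. On $\C^S$, every monomial of $\cR$ has degree at least two in $z'$. Hence $\rho(\tilde z)\lec y^2$ and $\|D\cR(\tilde z)|_{\C^S}\|\lec y$. By \eqref{v}, $|\tilde v|\lec y^2+\tilde\ell^2$. For every component $j\in S$ of $\tilde z'$, Lemma \ref{act} now gives
\[
\Big|\frac d{dt}J_j(\tilde z)\Big|\lec y^2\tilde\ell+y^4+y\tilde\ell^2 .
\]
The sum of these $J_j(\tilde z)$ is comparable to $y^2$. Integrating from $t$ to infinity,
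\[
y^*(t)^2\le O_\psi(t^{-1/2})\,y^*(t)^2+O_\psi(t^{-2})\,y^*(t).
\]
So $y=O_\psi(t^{-2})$, and $|z'|=O_\psi(t^{-3/2})$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Solutions with a prescribed rate}

We prove Theorem \ref{sharp}. Fix $m$ and $d\in\{N_{mk}:k>m\}$, and let $k$ be the least index with $N_{mk}=d$. Since $N_{mj}$ is nonincreasing in $j$, we have $F_d=\sum_{j\ge k}|z_j|^2$. Let
\[
\Sigma=\{j<k:j\ne m\},\qquad b=1/(d-1),\qquad\varrho(t)=n^{-1}t^{-b/2}.
\]
For $w\in\C^\Sigma$ consider the solution with
\[
\psi(t_0)=\Phi\big(n\be_m+\varrho(t_0)\be_k+w\big)\in H^1\cap L^1 .
\]
For these data $\ell_0=u_0=0$. We will choose a constant $M\ge2$ depending only on $V$. We then take $\de\ll M^{-2}$, and finally $t_0$ large depending on $M$, $\de$ and $n$.

\begin{lemma}\label{boot}
Let $T<\infty$. If $z_\Sigma(T)=0$ and $|z'|\le M\varrho$ on $[t_0,T]$, then $|z'|\le\frac12M\varrho$ on $[t_0,T]$.
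\end{lemma}

\begin{proof}
By Lemma \ref{stab}, $\big||z_m|-n\big|\lec M\varrho(t_0)$. So \eqref{near} holds with $t_1=t_0$. The function $h_0$ is supported in $[t_0,2t_0]$, and $\|h_0\|^2\lec\e^3M^2\varrho(t_0)^2$. Hence $\de^{-2}[h_0]^2\lec M^2\varrho^2$. By \eqref{rb} with $d=N$, $P\lec M^2\varrho^2+\de B$. Since $t^{3/2}\varrho^2$ and $t^{3/2}B$ are nondecreasing, the same bound holds for $[\rho]^2$. Thus
\begin{equation}\label{Bb}
B\lec M^2\varrho^2 .
\end{equation}

Let $\hat P=P+F(T)$. We have $F(T)=F_d(T)$, and
\[
n^{-2}\int_t^T(n^2F)^{d+1}\lec M^{2d+2}t^{-b}\varrho^2\le\varrho^2 .
\]
So \eqref{rb} and \eqref{Bb} give $\hat P\le C_1(F_d+\varrho^2)$, with $C_1$ independent of $M$. Put $y=\hat P/\varrho^2$. Then $y(t_0)\le2C_1$. Whenever $y\ge2C_1$ we have $F_d\ge\hat P/(2C_1)$, and \eqref{rc} gives $t\dot y\le by-cy^d$. Hence $y$ is bounded independently of $M$. By \eqref{ra}, $F\le C_2\varrho^2$ with $C_2$ independent of $M$. Choose $M^2\ge4C_2$.
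\end{proof}

Let $\mathcal O$ be the set of $(w,T)\in\C^\Sigma\times[t_0,\infty)$ such that $|z'|<M\varrho$ on $[t_0,T]$. It is relatively open and bounded in $w$. By Lemma \ref{boot}, the continuous map $(w,T)\mapsto z_\Sigma(T)$ has no zero on the relative boundary of $\mathcal O$. At $T=t_0$ this map is the identity on a ball around $0$. By the general homotopy invariance of the Brouwer degree, it has a zero $(w_T,T)\in\mathcal O$ for every $T$. If $\Sigma=\emptyset$, this is an ordinary continuity argument.

Let $w$ be a limit point of $w_T$ as $T\to\infty$. Its solution satisfies
\[
|z'|\le M\varrho,\qquad\big||z_m|-n\big|\lec M\varrho(t_0)\qquad\text{for all }t\ge t_0 .
\]
So it converges to the $m$-th family, and $n_+\to n$ as $t_0\to\infty$. The proof of \eqref{Bb} applies with $T=\infty$. By \eqref{ra},
\[
\varrho(t_0)^2\le F(t_0)\lec P(t_0)+\de M^2\varrho(t_0)^2,
\]
so $P(t_0)\gec\varrho(t_0)^2$. Moreover $F_{d-1}(t_0)=0$. Lemma \ref{lower} with $t_1=t_2=t_0$ gives $|z'|\gec\varrho$.

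Thus $|z'|\sim\varrho$. Comparing with Propositions \ref{res} and \ref{rad}, we see that this solution satisfies \eqref{rate} with the prescribed $d$. This proves Theorem \ref{sharp}.

\section{Escaping from an excited state}

We prove Theorem \ref{mfd}. By Proposition \ref{glob}(iii), the data lie in $\cM_m$ exactly when $\lim|z_m|>0$. Fix such a solution $\psi^\circ$, with limit $n$. Let $Q=Q_{m,n}$, and let $E$ be its frequency.

\subsection{Existence in every fiber}

Let $0<\nu\ll n$. We restart the evolution at a large time, again called $t_0$. Solve Duhamel's formula for \eqref{xieq} for its free term, and use \eqref{HLS} and Proposition \ref{glob}. This shows that, for $\psi^\circ$, the quantity $\|\ell_0+u_0^2\|_{L^2_t}+\|u_0\|_{L^\infty_t}$ tends to zero as $t_0\to\infty$.

We can therefore choose $t_0$ with $|z^\circ_{<m}(t_0)|<\nu$, and a ball $\mathcal V\subset\C^{K-m+1}\times P_cH^1$ of radius at most $\nu$ around $(z^\circ_{\ge m},\xi^\circ)(t_0)$, on which
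\[
\sigma+\|u_0\|_{L^\infty_t}^2+\big||z_m(t_0)|-n\big|<\nu .
\]
Here $\sigma$ is as in Lemma \ref{stab}. Let $\mathcal D=\{z_{<m}\in\C^m:|z_{<m}|<C_*\nu\}$, with $C_*$ a large constant. Call a point of $\mathcal D\times\mathcal V$ \emph{trapped} if the solution with these coordinates at $t_0$ has $z_{<m}\to0$. By Lemma \ref{stab} and Proposition \ref{glob}(ii), trapped solutions satisfy
\begin{equation}\label{trap}
|z'|+\big||z_m|-n\big|+u^2\lec\nu\qquad(t\ge t_0).
\end{equation}
So a point is trapped if and only if $\lim|z_m|>0$. For $m=0$ every point is trapped. Hence $\cM_0$ is open.

Let $m\ge1$ and fix a point of $\mathcal V$. By Lemma \ref{stab}, the map $z_{<m}(t_0)\mapsto z_{<m}(T)$ has no zero on $\partial\mathcal D$, for any $T$. It is homotopic to the identity, so it has a zero. Take a limit point of these zeros as $T\to\infty$. Its solution satisfies $|z'|+\big||z_m|-n\big|\lec\nu$ for all $t\ge t_0$. So it lies in $\mathcal D$ and is trapped. Thus \emph{over every point of $\mathcal V$ there is a trapped point}.

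\subsection{Uniqueness and Lipschitz dependence}

Now assume $e_{m-1}<2e_m$, so that $\cU=\{0,\dots,m-1\}$. Let $\cL=-i(\cE''(Q)-E)$, acting on the real Hilbert space $L^2$, and let $Z=D\Phi(n\be_m)\C^{\cU}$.

\begin{lemma}\label{grow}
For $w\in Z$ and $\tau\ge0$ we have $\|e^{\tau\cL}w\|_2\gec e^{cn^4\tau}\|w\|_2$.
\end{lemma}

\begin{proof}
Take the data $\Phi(n\be_m+sa)$ at $t_0$, with $a\in\C^\cU$, $|a|=1$ and $s\to0$. On any fixed time interval $F=O(s^2)$. Also $\|h_0\|^2\lec\e^3s^2$. By Proposition \ref{glob}(i) and Lemma \ref{uns},
\[
\int_{t_0}^tg\lec\de n^4\int_{t_0}^t\zeta^2+\de s^2+o(s^2).
\]
Integrating the inequality for $\dot\Lambda_u$ now gives $\zeta(t)^2\ge cs^2+cn^4\int_{t_0}^t\zeta^2$ for small $s$. Hence
\[
\|\psi(t)-e^{-iE(t-t_0)}Q\|_2\gec\zeta(t)\gec s\,e^{cn^4(t-t_0)} .
\]
Divide by $s$ and let $s\to0$.
\end{proof}

In the rest of this section, constants may depend on $n$, but not on $\nu$ or $t_0$.

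The operator $\cL$ differs from $\cL_0=-i(-\Delta-E)$ by a bounded decaying potential. By Duhamel's formula and local smoothing, $e^{\cL}-e^{\cL_0}$ is compact. So the spectrum of $A=e^\cL$ outside the unit disc consists of isolated eigenvalues of finite multiplicity. Choose $1<r<e^{cn^4}$ such that $A$ has no spectrum of modulus $r$. Let $P_u$ be the finite rank Riesz projection for the spectrum of modulus greater than $r$. In a suitable equivalent norm $\|\cdot\|_*$,
\[
\|AP_uw\|_*\ge r'\|P_uw\|_*,\qquad\|A(1-P_u)w\|_*\le r\|(1-P_u)w\|_*,\qquad r'>r .
\]
We have $P_u(iQ)=0$, because $\cL(iQ)=0$. By Lemma \ref{grow}, $P_u$ is injective on $Z$. Hence for some $a>0$ the cone
\[
\mathcal C=\{w:\|P_uw\|_*\ge a\|(1-P_u)w\|_*\}
\]
contains a conical neighborhood of $Z\setminus\{0\}$.

\begin{lemma}\label{cone}
Let $\nu$ be small, and let $\psi_1\ne\psi_2$ be trapped solutions. Let $\theta_i$ be the argument of $z_m$ for $\psi_i$, and put $w=e^{-i\theta_1}(\psi_2-\psi_1)$. Then $w(t_0)\notin\mathcal C$.
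\end{lemma}

\begin{proof}
By \eqref{trap} and \eqref{v}, we can write $\psi_i=e^{i\theta_i}(Q+q_i)$ with $\|q_i\|_4+|\dot\theta_i+E|\lec\nu^{1/2}$. The equation gives
\[
|\partial_tw-\cL w|\lec\nu^{1/2}|w|+(|Q|+|q_1|+|w|)(|q_1|+|w|)|w| .
\]
The $H^1$ bound gives $\|w\|_4\lec\|w\|_2^{1/4}$. On $[t,t+1]$, Strichartz estimates bound $w$ in $L^\infty_tL^2\cap L^{8/3}_tL^4$ by $C\|w(t)\|_2$. Estimating the right side above in $L^1_tL^2+L^{8/5}_tL^{4/3}$, we get
\[
\|w(t+1)-Aw(t)\|_2\lec\big(\nu^{1/2}+\|w(t)\|_2^{1/4}\big)\|w(t)\|_2 .
\]

Let $\nu\ll\nu_0\ll1$. As long as $\|w(t)\|_2\le\nu_0$, the condition $w(t)\in\mathcal C$ implies $w(t+1)\in\mathcal C$ and $\|P_uw(t+1)\|_*\ge r\|P_uw(t)\|_*$. Suppose that $w(t_0)\in\mathcal C$. Since $0<\|w(t_0)\|_2\lec\nu$, there is then a time at which $w\in\mathcal C$ and $\|w\|_2\sim\nu_0$. At that time $\|P_uw\|_2\gec\nu_0$.

On the other hand, $w=(e^{i\vartheta}-1)Q+q$ with $\vartheta=\theta_2-\theta_1$, $\|q\|_4\lec\nu^{1/2}$ and $\|q\|_2\lec1$. Pairing with $Q$ gives $|e^{i\vartheta}-1|\lec\nu_0+\nu^{1/2}$. Since $P_u$ has finite rank and $L^{4/3}\cap L^2$ is dense in $L^2$, we have $P_uq\to0$ uniformly as $\nu\to0$. Using $P_u(iQ)=0$, we obtain
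\[
\|P_uw\|_2\lec|1-\cos\vartheta|+\|P_uq\|_2\lec\nu_0^2+o(1)\qquad(\nu\to0).
\]
This is a contradiction if we take first $\nu_0$ and then $\nu$ small.
\end{proof}

Let $(z^i,\xi^i)$, $i=1,2$, be two trapped points, and put $\varkappa=|z^2_{\ge m}-z^1_{\ge m}|+\|\xi^2-\xi^1\|_2$. By \eqref{xi} and gauge covariance,
\[
w(t_0)=D\Phi(n\be_m)\,e^{-i\theta_1}(z^2_{<m}-z^1_{<m})+O_{L^2}\big(\varkappa+\nu^{1/2}|z^2_{<m}-z^1_{<m}|\big).
\]
The first term lies in $Z$. So Lemma \ref{cone} forces $|z^2_{<m}-z^1_{<m}|\lec\varkappa$. Together with \S7.1, this shows that the trapped set is the graph of a Lipschitz map $\mathcal V\to\mathcal D\subset\C^m$. The flow up to time $t_0$ is a local diffeomorphism of $H^1$. Pulling the graph back by it proves Theorem \ref{mfd}.

\section{Data below the second excited energy}

We prove Theorem \ref{low}. Constants may now depend on $e_*$. Let $2\cE[\psi_0]<e_*\|\psi_0\|_2^2$. Since the solution is small and its energy is negative, $\|\nabla\psi\|_2\lec\|\psi\|_2$, and hence $\|\psi\|_4^4\lec\e^2\|\psi\|_2^2$. With $x_j=(\phi_j,\psi)$, the conservation laws give
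\[
(e_*+C\e^2)\|\psi\|_2^2\ge(\psi,H_0\psi)\ge e_2\|\psi\|_2^2-|e_0|(|x_0|^2+|x_1|^2).
\]
Thus $|x_0|+|x_1|\gec\|\psi_0\|_2$ for all time.

Define $\cB$, $\cA$, $\rho$ and $\Phi$ with $N=2$. This requires only the assumed form of A2. Since $z_j=x_j+O(\|\psi\|_2^3)$, the trajectory stays in the rotation invariant cone
\begin{equation}\label{lowcone}
|z_0|+|z_1|\ge c|z|,
\end{equation}
and $|z|\sim\|\psi_0\|_2$. We check Lemma \ref{mono} and A3 on this cone.

The condition $e_0<2e_1<4e_2$ gives $N_{mk}=2$ and $2\be_k-\be_m\in\cA$ for all $m\le1$ and $k>m$. Let $a\ge b$ be as in Lemma \ref{mono}. Choose $j\le1$ with $|z_j|\gec a$, and $l\ne j$ with $|z_l|\ge b$. One of $2\be_j-\be_l$ and $2\be_l-\be_j$ lies in $\cA$. So $\rho\gec ab^2$, and the rest of Lemma \ref{mono} follows as before.

Every $\al\in\cA$ has the form $\be_k+\be_l-\be_j$ with $j<k,l$. Hence $|z^\al|^2\le|z_j|^2(|z_k|^4+|z_l|^4)$. If $j\ge2$, we bound $|z_j|$ by \eqref{lowcone}. By \eqref{cubicFGR},
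\[
\rho^2\lec\sum_{m\le1,\ k>m}|z_m|^2|z_k|^4\lec\sum_\cA\Gamma_\al|z^\al|^2 ,
\]
which is A3 on the cone.

Lemma \ref{mono} and A3 were applied only at points of the trajectory, at their rotations, and at the nearby points $\tilde z$ of \S5.3. The one exception is the positivity of $\Gamma_\al$ in Lemma \ref{uns}, which now follows from \eqref{cubicFGR}. So \S\S3--4 apply, and they give a limit with $m\le1$ and $n_+\sim\|\psi_0\|_2$. For such $m$ all $N_{mk}$ equal $2=N$, so \S5 applies as well.

The auxiliary data in \S\S6--7 can be taken arbitrarily close in $H^1$ to $Q_{m,n}$, $m\le1$, or to $\psi^\circ(t_0)$. They therefore satisfy the strict energy inequality, and those sections apply too. This proves Theorem \ref{low}.

\end{document}
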